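\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title{Donaldson--Thomas invariants and Stokes factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\DT}{\operatorname{DT}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\clockwise}{\mathop{\stackrel{\curvearrowright}{\prod}}}

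\begin{document}

\begin{abstract}
We show that every variation of stability data on the Poisson algebra of a torus, however fast its invariants grow, is locally the Stokes data of an isomonodromic family of irregular connections. The coefficients of the family are power series with entire Borel transform, and the family is unique up to gauge. Conversely, the Stokes data of any such family obey the support property and the wall--crossing formula. For the Donaldson--Thomas invariants of a Calabi--Yau category of dimension three, the family exists over the whole space of stability conditions, and is locally given by a convergent complex hyperk\"ahler metric.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

This paper is about the passage from abelian to triangulated categories in the work of Bridgeland and Toledano Laredo \cite{BTL}. To a stability condition $Z$ on the modules over a finite--dimensional algebra, they attach a connection
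\begin{equation}\label{eq:BTL}
d-\Big(\frac{Z}{t^2}+\frac{f}{t}\Big)dt
\end{equation}
whose Stokes factors count the semistable modules. Wall--crossing becomes isomonodromy, and $f$ is Joyce's generating function \cite{J}. Both \cite{J} and \cite{BTL} ask for a similar structure on the space of stability conditions of a derived category of coherent sheaves. The case of most interest is that of a compact Calabi--Yau threefold.

We construct such a structure from the numerical Donaldson--Thomas invariants, with no hypothesis on their growth. To do so we let $f$ depend on $t$, in a controlled way. We also show that some change of this kind is forced once the invariants grow as fast as they are expected to for compact threefolds.

\subsection{}\label{ss:input}

Let $\Gamma$ be a lattice with a non--degenerate skew form, and put $V=\Hom(\Gamma,\C)$. The functions $x_\gamma=e^{\theta(\gamma)}$ of $\theta\in V$ are the characters of a symplectic torus. We denote by $T$ a bounded tubular neighbourhood of its maximal compact subgroup. Let $M$ be a connected complex manifold with a local biholomorphism $Z\colon M\to V$. A basis of $\Gamma$ gives coordinates $z_i$ on $M$ and $\theta_i$ on $T$.

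Following Kontsevich and Soibelman \cite{KS1}, a \emph{variation of stability data} on $M$ is a collection of numbers $\epsilon_\gamma(m)$, for $\gamma\in\Gamma$ and $m\in M$, satisfying two axioms: the support property and the wall--crossing formula. These are recalled in Section \ref{se:data}. To each ray $\ell\subset\C^*$ one attaches the formal symplectomorphism
\begin{equation}\label{eq:Sl}
S_\ell=\exp\Big(\sum_{Z(\gamma)\in\ell}\epsilon_\gamma x_\gamma\Big).
\end{equation}

This notion axiomatises the Donaldson--Thomas theory of a Calabi--Yau category of dimension three \cite{JS,KS1,Br3}. There $M$ is a component of the space of stability conditions and $\epsilon_\gamma=\pm\DT(\gamma)$. For projective threefolds, see \cite{Li,Ch} for the existence of stability conditions and \cite{To} for wall--crossing in the derived category. We take the two axioms as given, and use nothing else about the invariants.

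\subsection{}

Two things go wrong in the triangulated case. First, Stokes rays occur in every half--plane. A class can then be decomposed in infinitely many ways, and the finite Lie series of \cite{J,BTL} become infinite. Secondly, for compact threefolds the entropy of black holes leads one to expect that $\log|\DT(\gamma)|$ grows like $\|\gamma\|^2$. The series in \eqref{eq:Sl} then converges nowhere.

The first difficulty has been met by adding formal parameters \cite{FGS,BSt} or by working with formal expansions \cite{AP}. Bridgeland \cite{Br3,Br4} recast it as a non--linear Riemann--Hilbert problem, whose solution should give a complex hyperk\"ahler metric with a homothety \cite{BS}, called a Joyce structure. This problem has been solved in examples, see for instance \cite{Br3,BM}. It is only posed when the invariants grow at most exponentially. The analytic stability data of \cite{KS2} are subject to a convergence condition of the same kind. None of these approaches deals with the second difficulty.

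\subsection{}

Our starting point is that a connection can have Stokes factors even when its coefficients diverge. What matters is that the coefficients should have no Stokes phenomenon of their own. Let $\E$ be the ring of series $\sum a_nt^n$ whose Borel transform $\sum a_n\zeta^n/n!$ is entire. Such a series defines a function on a disc, up to an error smaller than $e^{-K/|t|}$ for every $K$. Each coefficient of a Stokes factor is an effect of size $e^{-Z(\gamma)/t}$, and so survives this ambiguity.

By an \emph{isomonodromic family} on $M$ we mean a flat connection
\begin{equation}\label{eq:nabla}
\nabla=d-\Big(\frac{Z}{t^2}+\frac{f}{t}\Big)dt+\frac{dZ}{t}+\sum_iA_i\,dz_i,
\end{equation}
where $f$ and the $A_i$ are series of class $\E$ whose coefficients are Hamiltonian vector fields on $T$, holomorphic over $M$. Gauge transformations are also required to be of class $\E$.

\subsection{}

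The main result is a Riemann--Hilbert correspondence for these families.

\begin{thm}\label{th:main}\hfill
\begin{enumerate}
\item Every isomonodromic family on $M$ has Stokes factors of the form \eqref{eq:Sl}, and these define a variation of stability data.
\item Two families have the same Stokes factors if and only if they are gauge equivalent. The gauge transformation is then unique.
\item If $M$ is Stein, every variation of stability data on $M$ is the Stokes data of an isomonodromic family on $M$. This applies whenever $M$ is a component of the space of stability conditions on a triangulated category.
\end{enumerate}
\end{thm}

Thus the space of stability conditions carries a family of irregular connections, unique up to unique isomorphism, whose Stokes factors are the Donaldson--Thomas automorphisms. Its coefficients are holomorphic across all walls.

\subsection{}

Locally, the part of $\nabla$ along $M$ has a normal form which involves no divergent series.

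\begin{thm}\label{th:W}
Given a variation of stability data, every point of $M$ has a neighbourhood $U$ on which the variation is the Stokes data of a family with $A_i=\{\partial W/\partial\theta_i,-\}$. Here $W$ is a holomorphic function on $U\times T$, independent of $t$, and
\begin{equation}\label{eq:heavenly}
\frac{\partial^2W}{\partial z_i\partial\theta_j}-\frac{\partial^2W}{\partial z_j\partial\theta_i}+\Big\{\frac{\partial W}{\partial\theta_i},\frac{\partial W}{\partial\theta_j}\Big\}=0.
\end{equation}
The function $W$ determines all the numbers $\epsilon_\gamma$. If $\epsilon_{-\gamma}=\epsilon_\gamma$, it can be chosen to be odd in $\theta$.
\end{thm}

Equations \eqref{eq:heavenly} are Pleba\'nski's second heavenly equations, and a solution defines a complex hyperk\"ahler metric on $U\times T$ \cite{BS}. The Fourier coefficients of $W$ are holomorphic generating functions for the invariants, and \eqref{eq:heavenly} is a quadratic differential equation for them in which all sums converge. The function $W$ is not unique, and we do not claim that it exists globally.

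\subsection{}

To define a Joyce structure, $W$ would also have to be homogeneous of degree $-1$ in $Z$. In that case $f=\sum z_iA_i$ is independent of $t$, as in \eqref{eq:BTL}. Our third result shows that the divergence of $f$ is governed exactly by the growth of the invariants. For $k>1$, let $\E_k\subset\E$ consist of the series with $|a_n|\leq B^{n+1}(n!)^{1/k}$ for some $B$.

\begin{thm}\label{th:growth}
Let $p,k>1$ satisfy $1/p+1/k=1$. For a variation of stability data on $M$ the following are equivalent.
\begin{enumerate}
\item At some point of $M$ there is a bound $|\epsilon_\gamma|\leq\exp(B\|\gamma\|^p)$.
\item There is such a bound at every point of $M$.
\item Locally on $M$, the variation is the Stokes data of a family of class $\E_k$.
\end{enumerate}
\end{thm}

In particular a homogeneous $W$, or any convergent family, can only exist if (i) holds for all $p>1$. The expected growth for compact threefolds is the case $p=k=2$, where the connection is defined up to errors of size $e^{-c/|t|^2}$. Pioline and Vandoren \cite{PV} found an ambiguity of this size in the D--instanton series by a heuristic argument, and attributed it to fivebranes. Our results do not settle the existence of Joyce structures when the growth is exponential.

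\subsection{}

The proofs use several ideas from elsewhere. The classification of non--linear irregular singularities by sectorial normalisations goes back to Martinet and Ramis \cite{MR} and to \'Ecalle \cite{Ec}, in whose theory the elements of $\E$ play the part of constants. We represent series by almost holomorphic functions, in the manner of Dyn'kin \cite{Dy}. The integral equation of Section \ref{se:inverse} is that of Gaiotto, Moore and Neitzke \cite{GMN} in the conformal limit, with a different cutoff inserted for each class.

The closest earlier work is \cite{KS2}. There, analytic stability data are used to glue a torus bundle over a disc, and connections similar to \eqref{eq:nabla} are classified formally. It is also shown in \cite[\S2.6]{KS2} that the freedom to move $Z$ in an open set bounds the support. Tulli \cite{Tu} proves that Joyce structures have formal trivialisations with convergent Borel transform, and asks for their Stokes automorphisms. Theorem \ref{th:main}(i) provides Stokes factors whenever the Pleba\'nski function is holomorphic on $M\times T$.

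\subsection{}

The paper is organised as follows. Section \ref{se:data} recalls stability data, and Section \ref{se:conn} introduces the connections. In Section \ref{se:Stokes} we define their Stokes factors and prove parts (i) and (ii) of Theorem \ref{th:main}. Section \ref{se:inverse} solves the inverse problem locally, and proves Theorems \ref{th:W} and \ref{th:growth}. In Section \ref{se:global} we glue the local solutions over the space of stability conditions.

Throughout, $B$ and $c$ denote positive constants which may change from line to line. We fix a smooth function $\chi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\section{Stability data}\label{se:data}

In this section we recall the definitions of \cite[\S2]{KS1} in the form we need, and record two algebraic lemmas.

\subsection{The torus}

Fix a Euclidean norm on $\Gamma_\R$ and give $V$ the dual Hermitian norm. The torus $V/2\pi i\Gamma^\vee$ has the Poisson bracket $\{x_\alpha,x_\beta\}=\langle\alpha,\beta\rangle x_{\alpha+\beta}$, and we write $\omega$ for its symplectic form. Let $T_\rho$ be the tube $\|\Re\theta\|<\rho$, and put $T=T_1$. For a Laurent series we set
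\[\Big\|\sum\phi_\gamma x_\gamma\Big\|_\rho=\sum|\phi_\gamma|e^{\rho\|\gamma\|}.\]

We view vector fields both as derivations and as $V$--valued functions, and write $v_h=\{h,-\}$. Let $\g$ be the Lie algebra of holomorphic Hamiltonian vector fields on $T$. A symplectic vector field on a tube is Hamiltonian precisely when its constant Fourier coefficient vanishes. The bracket of two symplectic fields is Hamiltonian.

The signs in the twisted torus of \cite{KS1} can be absorbed into the $\epsilon_\gamma$ by choosing a quadratic refinement. A degenerate skew form is handled by doubling \cite[\S2.6]{KS1}. This replaces $\Gamma$ by $\Gamma\oplus\Gamma^\vee$ and $M$ by $M\times\Hom(\Gamma^\vee,\C)$, which is Stein if $M$ is.

\subsection{The groups $N_C$}

By a \emph{cone} we mean a closed convex cone $C\subset\Gamma_\R$ containing no line. Let $N_C$ be the group of formal symplectic maps
\begin{equation}\label{eq:S}
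S(y)=y+\sum_{0\neq\gamma\in C\cap\Gamma}a_\gamma\,x_\gamma(y),\qquad a_\gamma\in V.
\end{equation}
It is pro--unipotent. Each element is uniquely of the form $\exp(h)$, where $h=\sum h_\gamma x_\gamma$ is a formal sum over the same classes and $\exp(h)$ denotes the time one flow of $-v_h$.

Suppose that $Z\in V$ maps $C\setminus\{0\}$ into an open half--plane. Then every element of $N_C$ is uniquely a clockwise product over rays $\ell$ of factors supported on $Z^{-1}(\ell)$.

\subsection{Variations}

\emph{Stability data} with central charge $Z$ are numbers $\epsilon_\gamma\in\C$, for $0\neq\gamma\in\Gamma$, such that
\begin{equation}\label{eq:support}
\epsilon_\gamma\neq0\implies|Z(\gamma)|\geq c\|\gamma\|.
\end{equation}
The classes with $\epsilon_\gamma\neq0$ are called \emph{active}. If $\Sigma\subset\C^*$ is a closed acute sector, the active classes with $Z(\gamma)\in\Sigma$ generate a cone $C$, and we set
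\[S_\Sigma=\clockwise_{\ell\subset\Sigma}S_\ell\in N_C.\]
A ray is \emph{generic} for $Z$ if it contains no point of $Z(\Gamma)$.

\begin{defn}
A \emph{variation} on $M$ consists of stability data with central charge $Z_m$ for each $m\in M$, such that
\begin{enumerate}
\item[(V1)] the constant in \eqref{eq:support} can be chosen locally uniformly;
\item[(V2)] if the boundary rays of $\Sigma$ are generic at $m_0$, then each coefficient of $S_\Sigma(m)$ is constant near $m_0$.
\end{enumerate}
\end{defn}

The neighbourhood in (V2) may depend on the coefficient. We write $U(m,\delta)\subset M$ for a ball which $Z$ maps isomorphically onto the ball of radius $\delta$ about $Z_m$.

\subsection{}

The following is part of \cite[Theorem 3]{KS1}. We include a proof for convenience.

\begin{lemma}\label{le:continuation}
A variation on $M$ is determined by its value at one point.
\end{lemma}
\begin{proof}
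Put $\eta=\pi/100$. By (V1) there is a ball $U$ about $m_0$ on which $\arg Z(\gamma)$ varies by less than $\eta$, for every $\gamma$ which is active somewhere on $U$. Its radius is locally bounded below as $m_0$ varies. Take a sector $\Sigma$ of angle $\pi/3$. Let $C$ be the cone generated by those classes which are active somewhere on $U$ and whose central charge comes within an angle $\eta$ of $\Sigma$ on $U$. Define $C_1,C_2\subset C$ in the same way, using the two boundary rays.

Work in a quotient of $N_C$ in which only finitely many classes survive. The double coset $N_{C_2}S_\Sigma(m)N_{C_1}$ does not change if the boundary rays are moved slightly. By (V2) it is therefore locally constant, and so constant on $U$. Hence $S_\Sigma(m_0)=Q_2S_\Sigma(m)Q_1$ with $Q_i\in N_{C_i}$. Now factorise using $Z_m$. If $\ell\subset\Sigma$ makes an angle greater than $2\eta$ with both boundary rays, then $S_\ell(m)$ is the factor of $S_\Sigma(m_0)$ on $\ell$. So the data at $m_0$ determine the data on $U$.
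\end{proof}

\subsection{}

Bounds of order greater than one do not depend on how $S_\Sigma$ is presented.

\begin{lemma}\label{le:bounds}
Let $p>1$. Consider the numbers $\epsilon_\gamma$ with $Z(\gamma)\in\Sigma$, the coefficients $h_\gamma$ of $\log S_\Sigma$, and the coefficients $a_\gamma$ of $S_\Sigma$. If one of these collections is bounded by $\exp(B\|\gamma\|^p)$ for some $B$, then so are the other two.
\end{lemma}
\begin{proof}
Consider operators $P_\gamma$, for $0\neq\gamma\in C\cap\Gamma$, with $P_\gamma x_\beta=P_{\gamma,\beta}x_{\beta+\gamma}$. Call the collection \emph{bounded} if
\[|P_{\gamma,\beta}|\leq e^{B\|\gamma\|^p}(1+\|\beta\|)^{B\|\gamma\|}.\]
In an ordered decomposition $\gamma=\gamma_1+\dots+\gamma_l$ inside $C$, both $l$ and $\sum\|\gamma_i\|$ are $O(\|\gamma\|)$. The number of such decompositions is $e^{O(\|\gamma\|)}$. Since $\|\gamma\|\log\|\gamma\|=O(\|\gamma\|^p)$, boundedness is preserved if $P_\gamma$ is replaced by a sum of the products $P_{\gamma_1}\cdots P_{\gamma_l}$ with coefficients of modulus at most $1$.

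The exponential, the logarithm, ordered multiplication and Reineke's inversion of it are all of this form \cite[\S3]{BTL}. So the components of $\sum\epsilon_\gamma v_{x_\gamma}$, of $v_h$ and of the pullback $S_\Sigma^*$ are bounded or not together. Finally $S_\Sigma^*x_\beta=x_\beta\exp(\sum a_\gamma(\beta)x_\gamma)$, and the same count shows that this is bounded exactly when the $a_\gamma$ obey the stated bound.
\end{proof}

\section{Irregular connections}\label{se:conn}

We now introduce the coefficient rings, the connections and their gauge transformations.

\subsection{Series with entire Borel transform}

For a complex manifold $P$, let $\E(P)$ consist of the series $\sum a_nt^n$ with $a_n$ holomorphic on $P$ and $(|a_n|/n!)^{1/n}\to0$ locally uniformly. Define $\E_k(P)$ by requiring $|a_n|\leq B^{n+1}(n!)^{1/k}$ locally on $P$.

A function of $t$ is \emph{negligible} if it is $O(e^{-K/|t|})$ as $t\to0$, for every $K$. It is \emph{$k$--negligible} if it is $O(e^{-c/|t|^k})$ for some $c>0$.

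\begin{lemma}\label{le:rep}\hfill
\begin{enumerate}
\item Let $a$ be a bounded, locally Lipschitz function on a punctured disc, with $\partial a/\partial\bar t$ negligible. Then $a$ has an asymptotic expansion of class $\E$. If the expansion vanishes, $a$ is negligible. These statements hold uniformly in parameters.
\item Over a relatively compact subset of $P$, every element of $\E(P)$ is the Taylor series of a smooth function $a$ of $t$, holomorphic on $P$, such that $\partial a/\partial\bar t$ and all its derivatives are negligible.
\end{enumerate}
The same holds for $\E_k$ and $k$--negligible functions.
\end{lemma}
\begin{proof}
(i) Put $\mu_n=\sup|t|^{-n}|\partial a/\partial\bar t|$. Then $\mu_n=O(n!/K^n)$ for every $K$, and in the second case $\mu_n\leq B^{n+1}(n!)^{1/k}$. By the Cauchy--Pompeiu formula, $a$ differs by a holomorphic function from
\[\frac1\pi\int\frac{\partial a/\partial\bar\tau}{t-\tau}\,d^2\tau.\]
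Expanding the kernel in powers of $t$ gives, for small $t$,
\[|a_n|\leq B^{n+1}+B\mu_n,\qquad\Big|a(t)-\sum_{j<n}a_jt^j\Big|\leq(B^{n+1}+B\mu_n)|t|^n.\]
If all the $a_j$ vanish, take $n=\lfloor K/|t|\rfloor$, or $n=\lfloor c/|t|^k\rfloor$ with $c$ small.

(ii) Choose $\tau_n\to0$ with $n\tau_n\to\infty$ and $|a_n|\tau_n^n\leq Be^{-n}$. In the second case take $\tau_n=cn^{-1/k}$ for $n\geq1$. Set
\[a(t)=\sum_na_nt^n\,\chi(2-2|t|/\tau_n).\]
Any given derivative of the $n$th term is bounded by $e^{-n}$ times a power of $n$. That term is holomorphic outside $\tau_n/2\leq|t|\leq\tau_n$. On this annulus $n|t|\geq n\tau_n/2$, which tends to infinity, and in the second case $n\geq c/|t|^k$.
\end{proof}

We call the function constructed in (ii) a \emph{representative} of the series. By using representatives one sees that $\E$ and $\E_k$ are closed under products, differentiation and substitution into holomorphic functions. They are likewise closed under composition and inversion of maps of the form $\theta+O(t)$.

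\subsection{Families and gauge transformations}

We rewrite \eqref{eq:nabla} as
\[\nabla=d+d(Z/t)+A,\qquad A=\sum_iA_i\,dz_i-f\,\frac{dt}{t}.\]
Here $d(Z/t)$ is a one--form with values in the constant vector fields, and $\nabla$ acts on functions of $(m,t,\theta)$.

\begin{defn}
An \emph{isomonodromic family} on $M$ is a flat connection of this form, with $A_i$ and $f$ in $\E(M\times T)\otimes V$ and taking values in $\g$. A \emph{gauge transformation} is a formal map $g=\theta+u$, with $u\in t\,\E(M\times T)\otimes V$, whose logarithm takes values in $\g$. It carries $\nabla$ to $\nabla'$ if
\begin{equation}\label{eq:gauge}
dg+\partial_\theta g\cdot\big(d(Z/t)+A\big)=d(Z/t)+A'\circ g.
\end{equation}
\end{defn}

\subsection{}

A family is \emph{normalised} if $A_i$ and $f$ are $O(t^3)$.

\begin{lemma}\label{le:formal}\hfill
\begin{enumerate}
\item There is at most one gauge transformation between two families. If both are normalised, it has $u=O(t^3)$.
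\item Every family can be normalised by a convergent gauge transformation.
\item The $A_i$ determine $f$.
\item A symplectic map $g=\theta+O(t)$ satisfying \eqref{eq:gauge} has Hamiltonian logarithm.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $t^nu_n$ is the leading term of $u$, then $A_i'-A_i=t^{n-1}\partial u_n/\partial\theta_i+O(t^n)$. A non--zero element of $\g$ is not constant, so this leading coefficient is non--zero for some $i$.

(ii) Put $\eta=dZ-Z\,dt/t$. Let $t^n\sum A_\gamma v_{x_\gamma}$ be the leading term of $A$, where the $A_\gamma$ are scalar one--forms in $dz_i$ and $dt/t$. Flatness gives $\eta(\gamma)\wedge A_\gamma=0$. Since $dZ(\gamma)$ has norm $\|\gamma\|$, we can write $A_\gamma=h_\gamma\eta(\gamma)$, and $h=\sum h_\gamma x_\gamma$ is holomorphic on $M\times T$. The flow of $-t^{n+1}v_h$ removes the leading term. Do this for $n=0,1,2$.

(iii) The difference of two choices of $f$ commutes with every $\nabla_{\partial/\partial z_i}$. Its leading coefficient is thus independent of $\theta$, and so vanishes.

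(iv) The quotient of the symplectic vector fields by $\g$ is the abelian Lie algebra $V$. By \eqref{eq:gauge}, the image of $\log g$ in it is constant. It vanishes at $t=0$.
\end{proof}

\section{Stokes factors}\label{se:Stokes}

In this section we attach Stokes factors to an isomonodromic family. We show that they form a variation of stability data, and that they determine the family.

\subsection{Flat frames}

Fix a relatively compact ball $U_0\subset M$ and a number $\rho<1$, and replace the coefficients of $A$ by representatives on $U_0\times T_\rho$. The result is a smooth Hamiltonian connection, whose curvature is negligible by Lemma \ref{le:rep}. From now on $d$ denotes the full real differential in $(m,t)$.

We shall decrease $\rho$ by arbitrarily small amounts without comment. Uniform bounds then pass to $\theta$--derivatives and to the norms $\|\cdot\|_\rho$, and maps close to the identity can be composed and inverted.

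\begin{defn}
Let $U\subset U_0$ be a ball and $\Delta\subset\C^*$ an open convex sector. A \emph{flat frame} on $U\times\Delta$ is a map
\[X=\theta-Z_m/t+u(m,t,\theta),\]
defined for small $t\in\Delta$, holomorphic in $\theta\in T_\rho$ and locally Lipschitz in $(m,t)$, such that $u\to0$ as $t\to0$, and such that
\[\nabla X=dX+\partial_\theta X\cdot\big(d(Z/t)+A\big)\qquad\text{and}\qquad X^*\omega-\omega\]
are negligible. All estimates are to be uniform on compact subsets of $U$ and closed subsectors of $\Delta$.
\end{defn}

This notion does not depend on the choice of representatives. A representative of a gauge transformation carries flat frames to flat frames by composition. Flat frames on overlapping sectors which differ negligibly can be patched by a partition of unity in $\arg t$.

\subsection{Comparison of frames}

Let $C(U,\Delta)$ be the set of $\gamma\in\Gamma_\R$ such that $\Re(Z_m(\gamma)/t)\geq0$ on $U\times\Delta$. If $U(m,\delta)\subset U$, then moving $m$ shows that
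\begin{equation}\label{eq:decay}
\Re\big(Z_m(\gamma)/t\big)\geq\delta\|\gamma\|/|t|
\end{equation}
for $\gamma\in C(U,\Delta)$ and $t\in\Delta$. In particular $C(U,\Delta)$ is a cone.

Let $S\in N_{C(U,\Delta)}$ be as in \eqref{eq:S}. We write $X'\sim S\circ X$ if, for each $K$ and locally on $U\times\Delta$,
\[X'=X+\sum_{\|\gamma\|\leq L}a_\gamma x_\gamma(X)+O(e^{-K/|t|})\qquad\text{for all large }L.\]
This relation is compatible with composition in $N_{C(U,\Delta)}$. Given $X$ and $S$, it determines $X'$ up to a negligible error.

\begin{prop}\label{pr:compare}
For any two flat frames $X,X'$ on $U\times\Delta$ there is a unique $S\in N_{C(U,\Delta)}$ with $X'\sim S\circ X$.
\end{prop}
\begin{proof}
The map $\Theta=X'\circ X^{-1}$ is defined on the translated tube $T_\rho-Z_m/t$, where it has a Laurent expansion
\[\Theta(y)=y+\sum_{\gamma\in\Gamma}a_\gamma(m,t)\,x_\gamma(y).\]
On this tube $\Theta(y)-y\to0$. Also $d\Theta$ is negligible there, because $\nabla X'=(d\Theta)\circ X+\partial_y\Theta\cdot\nabla X$. Put $q_\gamma=\Re(Z_m(\gamma)/t)$. Cauchy's inequalities give
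\begin{equation}\label{eq:Fourier}
|a_\gamma|\,e^{-q_\gamma}\leq o(1)\,e^{-\rho\|\gamma\|},\qquad|da_\gamma|\,e^{-q_\gamma}\leq\nu(t)\,e^{-\rho\|\gamma\|},
\end{equation}
uniformly in $\gamma$, with $\nu$ negligible.

For fixed $\gamma$, the second bound shows that $da_\gamma$ is negligible. So $a_\gamma(m,t)$ differs negligibly from a constant $a_\gamma$. By the first bound, this constant vanishes unless $q_\gamma>0$ on $U\times\Delta$. The constants thus define a series $S$ supported on $C(U,\Delta)\setminus\{0\}$, and it is the only possible choice.

To bound the tail, move $m$ a small fixed distance $\delta$ in the direction in which $q_\gamma$ decreases fastest. Use the first bound of \eqref{eq:Fourier} at the far end of this segment, and the second along it. The result is
\[|a_\gamma(m,t)|\,e^{-q_\gamma}\leq e^{-\rho\|\gamma\|}\big(e^{-\delta\|\gamma\|/|t|}+\delta\nu(t)\big).\]
On a slightly smaller tube, the terms with $\|\gamma\|>L$ therefore sum to $O(e^{-\delta L/|t|})$. This proves $X'\sim S\circ X$.

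Finally, the Laurent coefficients of $\Theta^*\omega-\omega$ are negligible and tend to those of $S^*\omega-\omega$. Hence $S$ is symplectic.
\end{proof}

\subsection{Cutting off a divergent series}\label{ss:cutoff}

Conversely, every $S$ occurs. Let $S=\exp(h)\in N_C$, and suppose that \eqref{eq:decay} holds for all $\gamma\in C$ and $(m,t)\in U\times\Delta$. Given a large number $R$, choose numbers $R_\gamma\geq R$ with $|h_\gamma|\leq e^{\delta R_\gamma\|\gamma\|/2}$. Put $\lambda=1/|t|$ and
\[h^\lambda=\sum_\gamma\chi(\lambda-R_\gamma)\,h_\gamma x_\gamma.\]
Let $S^\lambda$ be the time one flow of $-v_{h^\lambda}$. Note that it does not depend on $m$.

\begin{lemma}\label{le:cutoff}
For large $R$, the map $S^\lambda$ is defined on $T_3-Z_m/t$ and has the following properties there.
\begin{enumerate}
\item Write $S^\lambda(\theta-Z_m/t)=\theta-Z_m/t+J(m,t,\theta)$. Then $J$ is holomorphic in $(m,\theta)$, smooth in $t$, and zero for $\lambda\leq R$. Along each ray, $J$ and each of its $\lambda$--derivatives are $O(e^{-c\lambda})$, uniformly in $R$.
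\item The derivative $\partial_\lambda S^\lambda$ is negligible, as are its derivatives. If $|h_\gamma|\leq\exp(B\|\gamma\|^p)$, the $R_\gamma$ can be chosen to make them $k$--negligible, where $1/p+1/k=1$.
\item If $X$ is a flat frame then so is $S^\lambda\circ X$, and $S^\lambda\circ X\sim S\circ X$.
\end{enumerate}
\end{lemma}
\begin{proof}
A non--zero term of $h^\lambda$ has $R_\gamma\leq\lambda$. On $T_4-Z_m/t$ it is thus bounded by $e^{(4-\delta\lambda/2)\|\gamma\|}$, which is at most $e^{-\delta\lambda\|\gamma\|/4}$ when $R$ is large. Differentiating costs powers of $\|\gamma\|$. This gives (i).

The terms of $\partial_\lambda h^\lambda$ have $R_\gamma\geq\lambda-1$, so the least $\|\gamma\|$ which occurs tends to infinity with $\lambda$. Under the stated bound we may take $R_\gamma=R\max(1,\|\gamma\|)^{p-1}$. These terms then have $\lambda\|\gamma\|\geq c\lambda^k$. This gives (ii).

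The first claim of (iii) follows from (ii) and the chain rule. For the second, note that $h^\lambda$ differs by $O(e^{-\delta L\lambda/5})$ from the Laurent polynomial $\sum_{\|\gamma\|\leq L}h_\gamma x_\gamma$. The flow of this polynomial is a series of the form \eqref{eq:S}, convergent on our tube for small $t$. Its coefficients agree with those of $S$ for $\|\gamma\|\leq cL$.
\end{proof}

\subsection{Canonical frames}

Let $\Delta(r,\phi)$ denote the open sector of half--angle $\phi$ bisected by a ray $r$.

\begin{thm}\label{th:frames}
Suppose that $U(m_0,\delta)\subset U_0$, and let $r$ be a ray.
\begin{enumerate}
\item There is a map $X_{m_0,r}$ which is a flat frame on $U(m_0,\delta\cos\phi)\times\Delta(r,\phi)$ for every $\phi<\pi/2$.
\item Let $r$ be generic at $m_0$. Suppose given flat frames on $U_\phi\times\Delta(r,\phi)$ for all $\phi<\pi/2$, where the $U_\phi$ are balls about $m_0$, and suppose that they differ negligibly from each other near $m_0$. Then they differ negligibly from $X_{m_0,r}$.
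\end{enumerate}
\end{thm}
\begin{proof}
For (ii), Proposition \ref{pr:compare} relates the two systems by an element $S$ which is independent of $\phi$. A class in its support has $\Re(Z_{m_0}(\gamma)/t)>0$ on the half--plane centred on $r$. This means that $Z_{m_0}(\gamma)\in r$, so $S=1$.

For (i), we may assume that the family is normalised. Rotating $Z$ and $t$ together, we may also assume that $r=\R_{>0}$. Write $s=1/t=x+iy$ and $q=\Re(sZ)$. In the fibre coordinate $\vartheta=\theta-i\Im(sZ)$ the connection is $d+dq+\tilde A$, where $\tilde A(\vartheta)=A(\vartheta+i\Im(sZ))$. Its pullback by a map $\vartheta=\Psi(\xi)=\xi+w(m,s,\xi)$ is $d+dq+E$, where
\begin{equation}\label{eq:E}
\partial_\xi\Psi\cdot E=\tilde A\circ\Psi-dw-\partial_\xi w\cdot dq.
\end{equation}
The map $X=\Psi^{-1}(\vartheta)-q$ satisfies $\nabla X=E\circ\Psi^{-1}$. So we need a symplectic $\Psi$ with $w\to0$ and $E$ negligible. We build it in three steps.

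\emph{Step 1: vertical lines.} Write $Z_{m_0}=a_0+ib$ with $a_0,b$ real, and restrict to the real slice $\Pi=\{Z=a+ib:\|a-a_0\|<\delta\}$. There $q=xa-yb$, and the equation $E(\partial_y)=0$ reads
\begin{equation}\label{eq:vertical}
Dw=\tilde A_y(\xi+w),\qquad D=\partial_y-b\cdot\partial_\xi.
\end{equation}
Consider functions of $y\in\R$ with values in the space with norm $\|\cdot\|_\rho$. Let $\cW$ be the Banach space of those which are bounded, continuous and tend to zero as $y\to-\infty$. On the $\gamma$th Fourier coefficient, $D$ acts as $\partial_y-b(\gamma)$. So $D$ has no kernel in $\cW$. It has the right inverse
\[(G\psi)_\gamma(y)=\int_{\mp\infty}^ye^{b(\gamma)(y-y')}\psi_\gamma(y')\,dy',\]
where we integrate from $-\infty$ if $b(\gamma)\leq0$ and from $+\infty$ otherwise. The exponential is at most $1$, so there are no small divisors. Approximating by finite Fourier sums, we see that $G$ maps $L^1$ to $\cW$ with norm at most $1$.

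By the normalisation, the derivatives of $\tilde A_y$ of order $j\leq2$ in $(x,a)$ are $O(|s|^{j-4})$, and so are integrable in $y$. For large $x$, the map $w\mapsto G(\tilde A_y(\xi+w))$ is thus a contraction of a small ball in $\cW$, and is $C^1$ in $(x,a,w)$. Its fixed point solves \eqref{eq:vertical}, has norm $O(x^{-3})$, and is a $C^1$ function of $(x,a)$ with values in $\cW$.

Parallel transport preserves $\omega$, and after pullback it is a translation. So $D(\Psi^*\omega-\omega)=0$. The coefficients of this form lie in $\cW$, hence $\Psi^*\omega=\omega$.

\emph{Step 2: the other directions in the slice.} Let $e$ be a coordinate vector field for $x$ or $a$. Then $dq(e)$ is independent of $y$, so \eqref{eq:E} shows that $E(e)\in\cW$. Let $\Omega$ be the curvature of $d+dq+E$. It is the pullback of the curvature of $\nabla$, and so is negligible. Since $E(\partial_y)=0$, we have $DE(e)=\Omega(\partial_y,e)$. The mixed derivative of $w$ needed here exists by \eqref{eq:vertical}. It follows that $E(e)=G(\Omega(\partial_y,e))$, whence
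\[\|E(e)\|_\rho\leq\int_\R\|\Omega(\partial_y,e)\|_\rho\,dy=O(e^{-Kx})\]
for every $K$. This is negligible on $\Delta(r,\phi)$, where $x\geq|s|\cos\phi$.

\emph{Step 3: leaving the slice.} Take $(m,t)\in U(m_0,\delta\cos\phi)\times\Delta(r,\phi)$. There is a unique $m'\in\Pi$ at which $q$ has the same value as at $m$, given by $a-a_0=\Re(s(Z_m-Z_{m_0}))/x$. Extend $\Psi$ by parallel transport along the segment from $m'$ to $m$, keeping $s$ fixed. On this segment $dq=0$, so the transport is symplectic and moves $\vartheta$ by $O(t^3)$.

Parametrise the segments by $\tau\in[0,1]$. Then $E(\partial_\tau)=0$, and $\partial_\tau E(e)=\Omega(\partial_\tau,e)$ for each coordinate field $e$ of $(m,s)$. By Step 2, $E$ is negligible at $\tau=0$. It is therefore negligible at $\tau=1$.
\end{proof}

\subsection{Definition of the Stokes factors}\label{ss:def}

Let $r_1,r_2$ be generic at $m_0$, and suppose that the sector $\Sigma$ swept anticlockwise from $r_1$ to $r_2$ is acute. By Proposition \ref{pr:compare} there is a unique element $S_{r_1,r_2}$ with
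\[X_{m_0,r_2}\sim S_{r_1,r_2}\circ X_{m_0,r_1}.\]
Let $\gamma$ be in its support. Letting $\phi\to\pi/2$ shows that $Z_{m_0}(\gamma)\in\Sigma$. Taking $\phi=\pi/3$ and using \eqref{eq:decay} shows that
\begin{equation}\label{eq:auto}
|Z_{m_0}(\gamma)|\geq\tfrac12\delta\|\gamma\|.
\end{equation}

\begin{defn}
The \emph{Stokes factor} $S_\ell$ of $\nabla$ at $m_0$ is the factor on $\ell$ in the clockwise factorisation of $S_{r_1,r_2}$, for any such sector containing $\ell$.
\end{defn}

This is independent of the sector, because $S_{r_1,r_3}=S_{r_2,r_3}S_{r_1,r_2}$. It is also independent of $U_0$, $\rho$ and the gauge, by Theorem \ref{th:frames}(ii). Writing $S_\ell$ in the form \eqref{eq:Sl} defines stability data at $m_0$ with $S_\Sigma=S_{r_1,r_2}$.

\subsection{Wall--crossing}

The first part of the next result is Theorem \ref{th:main}(i).

\begin{prop}\label{pr:variation}\hfill
\begin{enumerate}
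\item The Stokes data of an isomonodromic family form a variation.
\item If the family is of class $\E_k$, then at each point $|\epsilon_\gamma|\leq\exp(B\|\gamma\|^p)$, where $1/p+1/k=1$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Condition (V1) follows from \eqref{eq:auto}. For (V2), take $m$ close to $m_0$, and rays $r_i'$ close to $r_i$ and generic at $m$. Define $Q_i$ by $X_{m,r_i'}\sim Q_i\circ X_{m_0,r_i}$. Given $\phi<\pi/2$, both frames are defined on
\[U(m_0,\tfrac12\delta\cos\phi)\times\Delta(r_i,\phi)\]
once $(m,r_i')$ is close enough to $(m_0,r_i)$. Taking $\phi=\pi/3$, we find that
\[S_{r_1',r_2'}(m)=Q_2\,S_{r_1,r_2}(m_0)\,Q_1^{-1}\]
in a group $N_C$ which does not depend on $m$.

A class in the support of $Q_i$ has $\Re(Z_{m_0}(\gamma)/t)>0$ on $\Delta(r_i,\phi)$. Since $r_i$ is generic, this excludes any given finite set of classes when $\phi$ is close to $\pi/2$. These classes are also absent from the factors $S_\ell(m)$ with $\ell$ between $r_i$ and $r_i'$, once $(m,r_i')$ is close enough. Hence any given coefficient of $S_\Sigma(m)$ is constant near $m_0$.

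(ii) By Lemmas \ref{le:rep} and \ref{le:formal}(ii), we may assume that the family is normalised and has $k$--negligible curvature. The errors in the proof of Theorem \ref{th:frames} are then $k$--negligible, and so is the function $\nu$ in \eqref{eq:Fourier}. Integrating along the bisector of $\Sigma$ from a fixed value of $t$ bounds the coefficients of $S_\Sigma$ by
\[|a_\gamma|\leq Be^{B\|\gamma\|}+B\int_0^\infty e^{B\|\gamma\|\lambda-c\lambda^k}\,d\lambda.\]
By Young's inequality this is at most $\exp(B\|\gamma\|^p)$, with a larger $B$. Now apply Lemma \ref{le:bounds}.
\end{proof}

\subsection{Uniqueness}

Together with Lemma \ref{le:formal}(i), the following proves Theorem \ref{th:main}(ii).

\begin{prop}\label{pr:unique}
Families $\nabla,\nabla'$ on $M$ with the same Stokes data are gauge equivalent.
\end{prop}
\begin{proof}
Fix $m_0$, and choose generic rays $r_j$ which divide $\C^*$ into acute sectors. Let $X_j$ and $X_j'$ be the canonical frames of the two families on $U(m_0,\delta/2)\times\Delta(r_j,\pi/3)$, and put $g_j=(X_j')^{-1}\circ X_j$. Each $g_j$ tends to the identity. Up to negligible errors it is symplectic and, by the chain rule, satisfies \eqref{eq:gauge}.

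Since the Stokes data agree, consecutive $g_j$ differ negligibly. Patching them gives a map $g$, defined for $t$ in a punctured disc, with the same properties. The connection forms are of type $(1,0)$, so the $(0,1)$ part of \eqref{eq:gauge} says that $\bar\partial g$ is negligible, in both $t$ and $m$.

By Lemma \ref{le:rep}, $g$ has an asymptotic expansion $\hat g$ of class $\E$. Its coefficients are continuous in $m$ and killed by $\bar\partial$ as distributions, so they are holomorphic. Equation \eqref{eq:gauge} shows that $dg$ has an asymptotic expansion too, and integration shows that this expansion is $d\hat g$. Hence $\hat g$ is symplectic and satisfies \eqref{eq:gauge} exactly. It is a gauge transformation by Lemma \ref{le:formal}(iv). By Lemma \ref{le:formal}(i), the series obtained for different $m_0$ and $\rho$ agree, and so define a gauge transformation on $M\times T$.
\end{proof}

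\section{The inverse problem}\label{se:inverse}

We now start from a variation of stability data and construct a family near a point $m_0$. The cutoffs of Section \ref{ss:cutoff} turn the divergent Stokes factors into small holomorphic maps. They depend on $t$ but not on $m$, and this is the source of the function $W$.

\subsection{A Riemann--Hilbert problem}\label{ss:RH}

Choose rays $r_j$, for $j\in\Z/N$, which are generic at $m_0$ and ordered anticlockwise, with consecutive angles less than $\pi/4$. Let $\Sigma_j$ be the sector from $r_{j-1}$ to $r_j$, and $\ell_j$ its bisector. Put $S_j=S_{\Sigma_j}(m_0)\in N_{C_j}$, where $C_j$ is generated by the active classes with central charge in $\Sigma_j$.

There are $\delta>0$ and a ball $U$ about $m_0$ such that \eqref{eq:decay} holds for $m\in U$, $t\in\Sigma_j$ and $\gamma\in C_j$. By (V1), the radius of $U$ is locally bounded below as $m_0$ varies. Let $S_j^\lambda$ be as in Lemma \ref{le:cutoff}.

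In the plane of $s=1/t$, let $\Lambda$ be the union of the half--lines $\Lambda_j=\{s:1/s\in\ell_j,\ |s|\geq R\}$. Subscripts $+$ and $-$ denote boundary values on $\Lambda_j$ from the sides of $r_j$ and $r_{j-1}$ respectively.

\begin{prop}
For large $R$ there is a function $X=\theta-sZ+u$, holomorphic on $U\times(\C\setminus\Lambda)\times T_2$, such that
\begin{equation}\label{eq:jump}
X_+=S_j^{|s|}\circ X_-\qquad\text{on }\Lambda_j.
\end{equation}
The function $u$ and its first two $s$--derivatives are uniformly small, extend continuously to each side of $\Lambda$, and tend to zero as $s\to\infty$. Moreover $u=u_1/s+O(s^{-2})$ in directions other than those of $\Lambda$.
\end{prop}
\begin{proof}
Let $\cC$ be the Cauchy integral over $\Lambda$, oriented so that $\cC_+-\cC_-=1$. We apply it to densities $\varphi$ in the Sobolev space $H^3_0(\Lambda)$, on which it commutes with differentiation. By the $L^2$ theory of the Cauchy integral on a finite union of rays, the maps $\cC_\pm\colon H^3_0(\Lambda)\to H^3(\Lambda)$ are bounded. Also $\cC\varphi$ and its first two derivatives are continuous up to each side of $\Lambda$, vanish at infinity, and are bounded by $B\|\varphi\|$. The constants do not depend on $R$.

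Let $J$ be the function on $\Lambda$ given by Lemma \ref{le:cutoff}(i). For $u=\cC\varphi$, equation \eqref{eq:jump} becomes
\[\varphi=J(m,1/s,\theta+\cC_-\varphi).\]
Expand the right--hand side in powers of $\cC_-\varphi$. The space $H^3(\Lambda)$ is a Banach algebra. The function $J$ is holomorphic on $T_3$ with values in $H_0^3(\Lambda)$, and has norm $O(e^{-cR})$. For large $R$ the right--hand side is therefore a contraction of a fixed small ball in $H^3_0(\Lambda)$, depending holomorphically on $(m,\theta)\in U\times T_2$. Its fixed point gives $u$. The last claim holds because $\varphi$ decays exponentially.
\end{proof}

\subsection{The connection}

Define a one--form with values in vector fields by
\[\cA=-(\partial_\theta X)^{-1}dX.\]
Away from $\Lambda$, the connection $d+\cA$ is flat and annihilates $X$.

\begin{prop}\label{pr:conn}
We have
\[\cA=d(Z/t)+\sum_iv_{\partial W/\partial\theta_i}\,dz_i+F\,ds,\]
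where $W$ is a holomorphic solution of \eqref{eq:heavenly} on $U\times T$. The vector field $F$ is Hamiltonian, and differs negligibly from a representative of a series $tf$ with $f$ of class $\E$. If $|\epsilon_\gamma(m_0)|\leq\exp(B\|\gamma\|^p)$, we can arrange that $f$ is of class $\E_k$.
\end{prop}
\begin{proof}
By \eqref{eq:jump}, the form $X^*\omega$ is continuous across $\Lambda$. It is thus entire in $s$, and it tends to $\omega$. So $X^*\omega=\omega$. Hence $\cA$ takes values in symplectic vector fields, and $u_1$ is symplectic. Define $W$, with zero constant Fourier coefficient, by requiring $u_1+v_W$ to be independent of $\theta$.

The maps $S_j^\lambda$ do not depend on $m$. Differentiating \eqref{eq:jump} therefore shows that
\[\cA(\partial/\partial z_i)=(1+\partial_\theta u)^{-1}(s\,e_i-\partial u/\partial z_i)\]
has no jump, where $e_i=\partial/\partial\theta_i$. It is entire in $s$ and of linear growth. Its expansion at infinity shows that it equals $se_i-\partial u_1/\partial\theta_i$, as claimed. Flatness in the directions of $U$ says that the left--hand side of \eqref{eq:heavenly} is independent of $\theta$. Its constant Fourier coefficient is zero, so it vanishes.

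The remaining component is $\cA(\partial_s)=Z+F$, where $F$ is bounded and tends to zero at infinity. Differentiating \eqref{eq:jump} along $\Lambda_j$ gives
\[(F_+-F_-)\,ds=-X_+^*\big(\partial_\lambda S_j^\lambda\circ(S_j^\lambda)^{-1}\big)\,d\lambda.\]
This vector field is Hamiltonian. So the constant Fourier coefficient of $F$ has no jump, and vanishes by Liouville's theorem.

By Lemma \ref{le:cutoff}(ii), the jump and its derivative along $\Lambda_j$ are negligible. Extend the jump to the $+$ side of $\Lambda_j$ using a cutoff in $\arg s$, and subtract it from $F$. This changes $F$ negligibly, and gives a function to which Lemma \ref{le:rep}(i) applies. The statement about $F$ follows. For the last claim, use Lemma \ref{le:bounds} and the $k$--negligible forms of the same lemmas.
\end{proof}

Replacing $F$ by its expansion gives an isomonodromic family $\nabla$ on $U$. The map $X$ is a flat frame for it on each of the sectors between the rays $\ell_j$.

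\begin{example}
Suppose that the skew form vanishes on the active classes. The Riemann--Hilbert problem is then linear, and for $Z_{m_0}(\gamma)\in\Sigma_j$ the Fourier coefficient of $W$ is
\[W_\gamma=\frac{\epsilon_\gamma}{2\pi i}\int_{\Lambda_j}\chi(|s|-R_\gamma)\,e^{-sZ(\gamma)}\,ds,\]
with the integral taken outwards. This differs from $\epsilon_\gamma/(2\pi iZ(\gamma))$ by an entire function of $Z(\gamma)$. In this case, then, $W$ is obtained from Joyce's generating function by inserting Mittag--Leffler convergence terms.
\end{example}

\subsection{Its Stokes factors}

\begin{prop}\label{pr:local}
The Stokes data of $\nabla$ are the given variation on $U$.
\end{prop}
\begin{proof}
Let $X_j$ be the restriction of $X$ to the sector between $\ell_j$ and $\ell_{j+1}$. Extend it to the interior $\Delta_j$ of $\Sigma_j\cup\Sigma_{j+1}$, by $S_j^\lambda\circ X$ on one side and by $(S_{j+1}^\lambda)^{-1}\circ X$ on the other. By \eqref{eq:jump} and Lemma \ref{le:cutoff}(iii), this is a flat frame, and $X_j\sim S_j\circ X_{j-1}$.

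We claim that $X_j$ extends to a flat frame on $\Delta(r_j,\phi)$ for any $\phi<\pi/2$, over a smaller ball about $m_0$. Consider a sector $\Delta_i$ which meets $\Delta(r_j,\phi)$ on the anticlockwise side of $r_j$. If $t$ lies in the intersection and $\gamma$ lies in one of $C_{j+1},\dots,C_i$, then
\[-\pi/4<\arg t-\arg Z_{m_0}(\gamma)<\phi.\]
So \eqref{eq:decay} holds near $m_0$, with a smaller $\delta$. Lemma \ref{le:cutoff} then gives a flat frame on the intersection which is $\sim(S_i\cdots S_{j+1})^{-1}\circ X_i$. The clockwise side is similar. These frames differ negligibly on overlaps, and can be patched.

By Theorem \ref{th:frames}(ii), $X_j$ differs negligibly from the canonical frame $X_{m_0,r_j}$. Hence $S_{r_{j-1},r_j}=S_j$, and the Stokes data at $m_0$ are the given ones. By Proposition \ref{pr:variation} and Lemma \ref{le:continuation}, the same is true on all of $U$.
\end{proof}

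\subsection{Proof of Theorem \ref{th:W}}

Propositions \ref{pr:conn} and \ref{pr:local} give the existence of $W$. By Lemma \ref{le:formal}(iii) it determines $\nabla$, and hence the Stokes data.

Suppose that $\epsilon_{-\gamma}=\epsilon_\gamma$. Choose the rays $r_j$ to be symmetric under $t\mapsto-t$, and take $R_{-\gamma}=R_\gamma$. Then $-u(m,-s,-\theta)$ comes from a solution of the same fixed point equation as $u$, and so equals $u$. Thus $u_1$ is even in $\theta$, and $W$ is odd.\qed

\subsection{Proof of Theorem \ref{th:growth}}

Suppose that the bound holds at $m_0$. By Propositions \ref{pr:conn} and \ref{pr:local}, the variation on $U$ is the Stokes data of a family of class $\E_k$. This shows that (ii) implies (iii). By Proposition \ref{pr:variation}(ii), the bound then holds at every point of $U$. The radius of $U$ is locally bounded below, so the set where the bound holds is open and closed. Hence (i) implies (ii). Finally, (iii) implies (i) by Proposition \ref{pr:variation}(ii).\qed

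\section{Stability conditions and Stokes data}\label{se:global}

It remains to prove Theorem \ref{th:main}(iii). We first check that spaces of stability conditions are Stein. We then write the gauge group as an intersection of Banach Lie groups, and apply the Oka principle.

\subsection{Pseudoconvexity}

Let $M$ be a component of the space of stability conditions on a triangulated category, satisfying the support property with respect to $\Gamma$ \cite{Br1,KS1}. The map $Z$ makes it an unramified Riemann domain over $V$.

\begin{lemma}\label{le:Stein}
The manifold $M$ is Stein.
\end{lemma}
\begin{proof}
For $0\leq\eta\leq1$ put
\[\psi_\eta(\sigma)=\sup_E\log\frac{\|[E]\|}{|Z_\sigma(E)|^{1+\eta}},\]
where $E$ runs over the $\sigma$--stable objects. If $\sigma'$ is close to $\sigma$, the $\sigma$--stable factors $E_i$ of a $\sigma'$--stable object $E$ have nearly equal phases. So $|Z_{\sigma'}(E)|\geq(1-\varepsilon)\sum|Z_\sigma(E_i)|$ with $\varepsilon$ small, while $\|[E]\|\leq\sum\|[E_i]\|$. The same holds with $\sigma$ and $\sigma'$ exchanged. It follows that $\psi_\eta$ is continuous.

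For $\eta>0$ the supremum is attained, by the support property. An object attaining it remains stable nearby. Thus at each point $\psi_\eta$ is touched from below by a pluriharmonic function, and so it is plurisubharmonic. As $\eta\to0$ we have $\psi_\eta\to\psi_0$, pointwise and locally boundedly. Hence $\psi_0$ is plurisubharmonic.

By Bridgeland's deformation theorem \cite{Br1,Br2}, there is a ball about each $\sigma$ of radius $c\,e^{-\psi_0(\sigma)}$, where $c$ is a universal constant. Consider a family of holomorphic discs in $M$ whose boundaries lie in a compact set. By the maximum principle, these radii are bounded below on the discs. So $M$ satisfies the continuity principle. It is Stein by Oka's solution of the Levi problem for Riemann domains, see \cite{DG}.
\end{proof}

\subsection{Banach groups of gauge transformations}

For $j\geq1$, let $\cB_j$ be the space of series $b=\sum b_{n,\gamma}t^nx_\gamma$ with finite norm $\|b\|=\sum|b_{n,\gamma}|\,w_j(n,\gamma)$, where
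\[w_j(n,\gamma)=\frac{j^n}{n!}\,e^{\rho_{j,n}\|\gamma\|},\qquad\rho_{j,n}=1-2^{-j}+\frac{2^{-j-1}}{n+1}.\]
The weight is submultiplicative, so $\cB_j$ is a Banach algebra. An element of $\E(U\times T)$ is the same thing as a series which defines a holomorphic map $U\to\cB_j$ for every $j$. The radius $\rho_{j,n}$ decreases with $n$, and this will absorb the loss of derivatives.

Let $\cN_j$ consist of the bounded operators $P$ on $\cB_j$ which commute with $t$, have image divisible by $t^3$, and have finite norm
\[\|P\|=\sup_{n,\gamma}\,(n+1)\,\|P(t^nx_\gamma)\|/w_j(n,\gamma).\]
Each such operator raises the order in $t$, so $\|P_1\cdots P_l\|\leq\|P_1\|\cdots\|P_l\|/l!$. The exponential, logarithm and Campbell--Hausdorff series therefore converge everywhere on the Banach algebra $\cN_j$. The Hamiltonian derivations form a closed Lie subalgebra $\g_j\subset\cN_j$. Thus $G_j=\exp(\g_j)$ is a contractible complex Banach Lie group.

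\begin{lemma}\label{le:Banach}
Let $u=t^3u'$ with $u'\in\cB_j\otimes V$. Then the operators $b\mapsto u\cdot\partial_\theta b$ and $b\mapsto b(\theta+u)-b$ lie in $\cN_j$, and depend holomorphically on $u'$.
\end{lemma}
\begin{proof}
The second operator sends $t^nx_\gamma$ to $\sum_{l\geq1}t^{n+3l}x_\gamma\,u'(\gamma)^l/l!$, and the first is the term $l=1$. Put $\eta=\rho_{j,n}-\rho_{j,n+3l}$, so that $\eta\geq2^{-j-2}(n+1)^{-2}$. The norm of the $l$th term, divided by $w_j(n,\gamma)$, is at most
\[j^{3l}\,\frac{n!}{(n+3l)!}\cdot\frac{\|\gamma\|^le^{-\eta\|\gamma\|}}{l!}\cdot\|u'\|^l.\]
The middle factor is at most $\eta^{-l}$, and $(n+3l)!/n!\geq(n+1)^{2l+1}\,l!$. The whole expression is thus at most
\[\frac{(2^{j+2}j^3\|u'\|)^l}{(n+1)\,l!}.\qedhere\]
\end{proof}

It follows that the gauge transformations over $U$ with $u=O(t^3)$ are exactly the maps from $U$ which are holomorphic with values in every $G_j$.

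An element of $\g_{j+1}$ is a derivation $u\cdot\partial_\theta$ with $u\in\cB_{j+1}\otimes V$. The ratio $w_j(n-3,\gamma)/w_{j+1}(n,\gamma)$ tends to zero as $(n,\gamma)\to\infty$. So the lemma gives a continuous inclusion $\g_{j+1}\subset\g_j$. It also shows that each element of $\g_{j+1}$ is the limit in $\g_j$ of its finite truncations, uniformly on bounded sets.

\subsection{Splitting a cocycle}

We use Bungart's form of the Oka principle \cite{Bu}: over a Stein manifold, a holomorphic principal bundle whose structure group is a complex Banach Lie group is holomorphically trivial if it is topologically trivial.

\begin{prop}\label{pr:split}
Let $\{U_a\}$ be an open cover of a Stein manifold $M$, and let $g_{ab}$ be a cocycle of gauge transformations of the form $\theta+O(t^3)$. Then $g_{ab}=g_a\circ g_b^{-1}$ for some gauge transformations $g_a$ over $U_a$.
\end{prop}
\begin{proof}
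The cocycle defines principal $G_j$--bundles $P_j$, with $P_{j+1}\subset P_j$. Since $G_j$ is contractible, each $P_j$ has a holomorphic section $\sigma_j$. Choose an exhaustion of $M$ by compact sets $K_j$. We modify the sections in turn.

For $j\geq2$, write $\sigma_{j+1}=\sigma_j\exp(D)$ with $D\colon M\to\g_j$ holomorphic. A finite truncation $D'$ of $D$ is holomorphic with values in every $\g_i$. Replace $\sigma_{j+1}$ by $\sigma_{j+1}\exp(-D')$. For a long enough truncation we then have $\sigma_{j+1}=\sigma_j\exp(D_j)$, where on $K_j$ the norm of $D_j$ in $\g_i$ is at most $2^{-j}$ for all $i<j$.

The sections now converge locally uniformly in each $P_i$. The limit is a holomorphic section of all the $P_i$ at once, and this is the required splitting.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Parts (i) and (ii) were proved in Section \ref{se:Stokes}. For (iii), take a variation on a Stein manifold $M$. By Proposition \ref{pr:local} and Lemma \ref{le:formal}(ii), there is a cover of $M$ by balls $U_a$ carrying normalised families $\nabla_a$ with the given Stokes data.

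By Proposition \ref{pr:unique} there are gauge transformations $g_{ab}$ carrying $\nabla_b$ to $\nabla_a$ on the overlaps. By Lemma \ref{le:formal}(i) they form a cocycle, and are of the form $\theta+O(t^3)$. Split the cocycle as in Proposition \ref{pr:split}. The transforms of the $\nabla_a$ by the $g_a^{-1}$ then agree on overlaps, and define an isomonodromic family on $M$ with the given Stokes data. The last statement of the theorem is Lemma \ref{le:Stein}.\qed

\end{document}
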